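\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\vol}{{\rm vol}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{Matsusaka's theorem for big line bundles\\ and uniform Fujita approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In his work on K-stability, Chi Li attached to a big line bundle $L$ on a projective $n$-fold $X$ the numbers $\fr_0=\vol(L)$ and $\fr_1=\la L^{n-1}\ra\cdot K_X$. We show that, when $X$ is not uniruled, they control $(X,L)$ birationally, with no nefness assumption and no Zariski decomposition. For $m\ge C(n)(1+\fr_1/\fr_0)$ the system $|K_X+mL|$ is birational and satisfies Koll\'ar--Matsusaka inequalities of optimal order. This gives birational boundedness and, when $K_X$ is nef, a uniform rate in Fujita's approximation theorem. We also extend the Hacon--McKernan--Xu bound on automorphism groups to all big line bundles, and remove nefness from Birkar's effective birationality theorem for pseudoeffective klt pairs. Examples in an appendix show that the hypotheses are needed.
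\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n$. If $L$ is an ample line bundle, then $L^n$ and $L^{n-1}\cdot K_X$ determine $(X,L)$ up to a bounded family, and determine $h^0(mL)$ up to a controlled error of order $m^{n-1}$. These are Matsusaka's big theorem and the Koll\'ar--Matsusaka inequalities \cite{Mat72, KM83}. The inequalities were extended to nef and big line bundles by Luo \cite{Luo89}.

For a line bundle that is only big, Li \cite{Li21} proposed to replace the two intersection numbers by
\[
\fr_0(L)=\vol(L),\qquad \fr_1(L)=\la L^{n-1}\ra\cdot K_X ,
\]
where $\la L^{n-1}\ra$ is the positive intersection product. He reduced the uniform Yau--Tian--Donaldson conjecture to the existence of Fujita approximations along which both numbers converge. Trusiani \cite{Tru26} has since constructed such approximations, which proves that conjecture.

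Those results concern one fixed $(X,L)$. Here we ask whether Li's two numbers control \emph{all} big line bundles uniformly, as their classical counterparts do. The classical arguments use that a nef and big line bundle has degree at least one on each subvariety through a general point. The positive part of a big line bundle is only a real b-divisor, and it has no such integrality. Indeed the literal extension of Matsusaka's theorem is false (Examples \ref{ex-adjoint} and \ref{ex-ruled}). We show that it becomes true after two corrections: one must add $K_X$, and on uniruled manifolds one more invariant is needed.

\begin{defn}\label{def-lambda}
A Fujita approximation of a big line bundle $L$ is a birational morphism $\pi:Y\to X$ from a projective manifold, together with $\bQ$-divisors $A$ nef and big and $E$ effective such that $\pi^*L\sim_\bQ A+E$. Let $a(L)$ be the infimum of the $t>0$ such that $K_Y+tA$ is pseudoeffective for some Fujita approximation. Set
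\[
\mu(L)=\max\{0,\fr_1(L)/\fr_0(L)\},\qquad \lambda(L)=1+\mu(L)+a(L).
\]
\end{defn}

If $X$ is not uniruled, then $K_X$ is pseudoeffective by \cite{BDPP13}. Hence $a(L)=0$ and
\begin{equation}\label{eq-lambda}
\lambda(L)=1+\fr_1(L)/\fr_0(L).
\end{equation}
If $L$ is nef, then $a(L)\le n+1$ for every $X$, since by Kawamata--Viehweg vanishing $K_X+jL$ has a nonzero section for some $1\le j\le n+1$.

We call a linear system \emph{birational} if it defines a birational map onto its image. We write $D^{[n]}$ for the self-intersection of the free part of $|D|$ on a resolution of its base ideal.

\begin{thm}\label{thm-main}
There is a constant $C$, depending only on $n$, with the following property. Let $L$ be a big line bundle on a projective manifold $X$ of dimension $n$, and let $\lambda=\lambda(L)$. Then for every integer $m\ge C\lambda$:
\begin{enumerate}
\item[(i)] The system $|K_X+mL|$ is birational.
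\item[(ii)] Both $n!\,h^0(X,K_X+mL)$ and $(K_X+mL)^{[n]}$ lie between
\[
(m-C\lambda)^n\,\vol(L)\qquad\text{and}\qquad (m+C\lambda)^n\,\vol(L).
\]
\item[(iii)] If $K_X+sL$ is nef for some $0\le s\le n+1$, then (i) and (ii) also hold with $mL$ in place of $K_X+mL$.
\end{enumerate}
Moreover $X$ is birational to a projective variety of degree at most $(C\lambda)^n\vol(L)$. In particular $\vol(L)\ge (C\lambda)^{-n}$.
\end{thm}

The linear dependence on $\fr_1/\fr_0$ in (ii) is optimal (Example \ref{ex-Fermat}). Part (iii) is a uniform Fujita approximation theorem. For instance, if $K_X$ is nef, then blowing up the base ideal of $|mL|$ recovers the volume with relative error at most $nC(1+\fr_1/\fr_0)/m$. The last assertion gives the birational form of Matsusaka's theorem.

\begin{cor}\label{cor-bounded}
Fix $n$ and positive numbers $v,w$. The non-uniruled projective manifolds of dimension $n$ that carry a big line bundle with $\fr_0=v$ and $\fr_1\le w$ are birationally bounded. So are the non-uniruled normal projective $n$-folds, with arbitrary singularities, that carry a nef and big $\bQ$-Cartier Weil divisor $P$ with $P^n=v$ and $P^{n-1}\cdot K_X\le w$.
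\end{cor}

The same two numbers bound symmetries.

\begin{thm}\label{thm-Hurwitz}
There is an integer $m_0$, depending only on $n$, with the following property. Let $X$ be a non-uniruled projective manifold of dimension $n$, let $G\subset\Aut(X)$ be a finite group, and let $L$ be a $G$-linearized big line bundle. Then the $G$-invariant sections of $m_0(K_X+L)$ define a birational map on $X/G$, and
\begin{equation}\label{eq-Hurwitz}
|G|\le m_0^n\,\vol(K_X+L)\le m_0^n\,\frac{(\fr_0(L)+\fr_1(L))^n}{\fr_0(L)^{n-1}}.
\end{equation}
\end{thm}

For $L=K_X$ this is the linear bound of Hacon--McKernan--Xu \cite{HMX13}. Fermat hypersurfaces show that \eqref{eq-Hurwitz} is sharp up to the constant.

The closest earlier work is that of Birkar \cite{Bir23}. He proved the next statement when $N$ is nef \cite[Theorem 1.3]{Bir23} and when $(X,B)$ is Calabi--Yau \cite[Corollary 1.4]{Bir23}. In the second case $N$ has a minimal model. In general it need not have one.

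\begin{thm}\label{thm-nonnef}
Let $\Phi\subset[0,1]$ be a DCC set of rational numbers. There is an integer $m_1=m_1(n,\Phi)$ with the following property. Let $(X,B)$ be a projective klt pair of dimension $n$ with coefficients in $\Phi$, and let $N$ be a big $\bQ$-Cartier integral divisor. If $K_X+B$ and $N-(K_X+B)$ are pseudoeffective, then $|mN|$ is birational for all $m\ge m_1$.
\end{thm}

The idea behind all three theorems is to recover integrality from a Fujita approximation. If $A$ is its nef part and $r\ge2$ is a fixed integer, then $rK_Y+\lceil rA\rceil$ is integral and is bounded by $r(K_Y+\pi^*L)$. It is also $\bQ$-linearly equivalent to $r$ times the log canonical divisor of a $\frac1{2r}$-lc pair, however complicated the approximation is. So it has a minimal model to which Birkar's theorem for nef divisors applies. The number $\fr_1$ is exactly what is needed to compare the resulting birational system with $L$.

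The limits of these results should be stated. They do not strengthen the Yau--Tian--Donaldson correspondence. They give a uniform rate for the volumes of Fujita approximations, but not for their first Riemann--Roch coefficients. They rest on the deep results of \cite{BCHM10, HMX14, Bir23}, and the constants are not made explicit.

Section \ref{sec-prel} collects the results that we quote. Theorem \ref{thm-Hurwitz} is proved in section \ref{sec-adjoint}. Theorems \ref{thm-main} and \ref{thm-nonnef} are proved in section \ref{sec-RR}. The appendix contains the examples.

\section{Preliminaries}\label{sec-prel}

\subsection{Positive intersection products}

Let $L$ be a big class on a projective manifold $X$ of dimension $n$. We use the following facts from \cite{BFJ09} and \cite[Sections 2.2 and 11.4]{Laz04}.
\begin{itemize}
\item The function $\vol^{1/n}$ is concave on the big cone, and for every class $D$,
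\begin{equation}\label{eq-diff}
\frac{d}{ds}\Big|_{s=0}\vol(L+sD)=n\,\la L^{n-1}\ra\cdot D .
\end{equation}
Hence $\la L^{n-1}\ra\cdot L=\vol(L)$. Also $\la L^{n-1}\ra\cdot D$ is nonnegative for pseudoeffective $D$, and is unchanged when $L$ and $D$ are pulled back by a birational morphism.
\item The volume of $L$ is the supremum of $A^n$ over its Fujita approximations. Each of them satisfies $A^{n-1}\cdot\pi^*H\le\la L^{n-1}\ra\cdot H$ for nef $H$.
\item (Siu's inequality) If $A$ and $H$ are nef, then $\vol(A-H)\ge A^n-nA^{n-1}\cdot H$.
\end{itemize}

\begin{lem}\label{lem-positive}
Let $L$ be a big line bundle on $X$.
\begin{enumerate}
\item[(a)] For $s>0$ we have $\vol(K_X+sL)\le (s+\mu(L))^n\vol(L)$.
\item[(b)] Let $\pi:Y\to X$ be a birational morphism of projective manifolds. Let $H$ be a nef class on $Y$ and $D$ a class on $X$ such that $\pi^*D-H$ is pseudoeffective. If $c\cdot\vol(L)>n\la L^{n-1}\ra\cdot D$, then $c\,\pi^*L-H$ is big.
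\item[(c)] Suppose that $L=P+F$ with $P$ nef, $F$ effective and $\vol(L)=P^n$. Then $\fr_1(L)=P^{n-1}\cdot K_X$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We may assume that $K_X+sL$ is big. The concave function $u\mapsto\vol(sL+uK_X)^{1/n}$ on $[0,1]$ lies below its tangent line at $0$. By \eqref{eq-diff} this line takes the value $\fr_0^{1/n}(s+\fr_1/\fr_0)$ at $u=1$.

(b) Let $A$ be the nef part of a Fujita approximation of $\pi^*L$. Omitting pullbacks, we have
\[
0\le A^{n-1}\cdot H\le\la(\pi^*L)^{n-1}\ra\cdot H\le\la L^{n-1}\ra\cdot D .
\]
In particular $c>0$. Siu's inequality gives
\[
\vol(c\,\pi^*L-H)\ge\vol(cA-H)\ge c^nA^n-nc^{n-1}\la L^{n-1}\ra\cdot D .
\]
The right-hand side is positive once $A^n$ is close to $\vol(L)$.

(c) We have $\vol(L+sK_X)\ge\vol(P+sK_X)$ for all $s$, with equality at $s=0$. Both sides are differentiable at $0$, so their derivatives there agree.
\end{proof}

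Part (b) is the version for big classes of the numerical step in Siu's effective Matsusaka theorem \cite{Siu93}.

\subsection{Results from birational geometry}

A pair is $\epsilon$-lc if all its log discrepancies are at least $\epsilon$. A set of real numbers is DCC if it contains no infinite strictly decreasing sequence.

\begin{thm}[\cite{BCHM10}]\label{thm-BCHM}
Let $(Z,B)$ be a projective $\bQ$-factorial klt pair. If $K_Z+B$ is big, then $(Z,B)$ has a $\bQ$-factorial minimal model. If $K_Z+B$ is not pseudoeffective, then some $(K_Z+B)$-MMP ends with a Mori fibre space.
\end{thm}

\begin{thm}[{\cite[Theorems 1.4 and 1.5]{HMX14}}]\label{thm-ACC}
Fix $n$ and a DCC set $I\subset[0,1]$. There is a finite set $I_0$ such that the following hold for every lc pair $(F,B)$ of dimension at most $n$ with coefficients in $I$.
\begin{enumerate}
\item[(a)] Every component of $B$ that contains an lc centre has its coefficient in $I_0$.
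\item[(b)] If $F$ is projective and $K_F+B\equiv0$, then all coefficients of $B$ are in $I_0$.
\end{enumerate}
\end{thm}

Here (a) is \cite[Theorem 1.4]{HMX14} applied near the generic point of the centre.

\begin{thm}[{\cite[Theorem 1.1]{Bir23}}]\label{thm-Birkar}
Fix $n$ and $\epsilon>0$. There is an integer $m=m(n,\epsilon)$ with the following property. If $Z$ is a projective $\epsilon$-lc variety of dimension $n$, and $N$ is a nef and big integral divisor such that $N-K_Z$ is pseudoeffective, then $|mN|$ is birational.
\end{thm}

\section{Adjoint linear systems of big divisors}\label{sec-adjoint}

We start with the rounding construction described in the introduction. Note that the denominators of $Q$ play no role in it.

\begin{prop}\label{prop-round}
Fix $n$ and an integer $r\ge2$. There is an integer $m=m(n,r)$ with the following property. Let $Z$ be a projective manifold of dimension $n$. Let $B$ be a $\bQ$-divisor with coefficients in $[0,1-\frac2r]\cap\frac1r\bZ$, and let $Q$ be a nef and big $\bQ$-divisor. Assume that $B+\{rQ\}$ has simple normal crossing support and that $K_Z+B+Q$ is big. Set
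\[
N=r(K_Z+B)+\lceil rQ\rceil .
\]
Then $|mN|$ is birational.
\end{prop}

\begin{proof}
Set $\Delta=\lceil rQ\rceil-rQ$. The divisor $B+\frac1r\Delta$ has simple normal crossing support and coefficients at most $1-\frac1r$. So $(Z,B+\frac1r\Delta)$ is $\frac1r$-lc. Since $Q$ is nef and big, there is an effective $\Theta\sim_\bQ Q$ such that $(Z,B+\frac1r\Delta+2\Theta)$ is klt. Set
\[
\Gamma=B+\tfrac1r\Delta+\Theta .
\]
Log discrepancies are affine functions of the boundary, so $(Z,\Gamma)$ is $\frac1{2r}$-lc. Moreover $N\sim_\bQ r(K_Z+\Gamma)$ is big.

Let $Z\dashrightarrow Z'$ be a $\bQ$-factorial minimal model of $(Z,\Gamma)$, and let $N'$ and $\Gamma'$ be the pushforwards. Then $N'$ is integral, nef and big. Log discrepancies do not decrease on passing to a minimal model. So $(Z',\Gamma')$ is $\frac1{2r}$-lc, and hence so is $Z'$. The divisor
\[
N-K_Z=(r-1)(K_Z+B+Q)+B+Q+\Delta
\]
is big, and therefore $N'-K_{Z'}$ is big. By Theorem \ref{thm-Birkar}, $|mN'|$ is birational for $m=m(n,\frac1{2r})$.

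On a common resolution, the pullback of $N$ is the pullback of $N'$ plus an effective divisor that is exceptional over $Z'$. Thus $H^0(Z,mN)=H^0(Z',mN')$.
\end{proof}

To treat quotients and pairs, we need to lower a boundary into the form required by Proposition \ref{prop-round} without losing pseudoeffectivity. Let $\Phi\subset[0,1)$ be a DCC set of rational numbers. Let $r\ge2$ be an integer such that $rb\ge1$ for all nonzero $b\in\Phi$. For $b\in\Phi$ define
\[
b^{(r)}=\begin{cases} b & \text{if } rb\in\bZ \text{ and } b\le 1-\frac2r,\\[2pt] \frac{\lfloor rb\rfloor-1}{r} & \text{otherwise.}\end{cases}
\]
Then $b^{(r)}\in[0,1-\frac2r]\cap\frac1r\bZ$. In the second case
\begin{equation}\label{eq-slack}
\tfrac1r\le b-b^{(r)}<\tfrac2r .
\end{equation}
For a divisor $B$ with coefficients in $\Phi$, define $B^{(r)}$ coefficient by coefficient. The proof of the next lemma follows a standard way of applying the ACC theorems to pseudoeffective thresholds, as in \cite{HMX14, Gon15}.

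\begin{lem}\label{lem-lower}
There is an integer $r=r(n,\Phi)$ as above with the following property. If $(Z,B)$ is a projective log smooth pair of dimension $n$ with coefficients in $\Phi$, and $K_Z+B$ is pseudoeffective, then $K_Z+B^{(r)}$ is pseudoeffective.
\end{lem}

\begin{proof}
Suppose not. Then for each large $j$ there is a counterexample $(Z_j,B_j)$ for $r_j=j!$. For $s\in[0,1]$ set
\[
B_j(s)=(1-s)B_j^{(r_j)}+sB_j .
\]
By Theorem \ref{thm-BCHM}, some $(K_{Z_j}+B_j(0))$-MMP ends with a Mori fibre space $Z_j'\to T_j$. We keep the same notation for divisors on $Z'_j$. The divisor $K_{Z'_j}+B_j(0)$ is negative on the contracted ray. The divisor $K_{Z'_j}+B_j(1)$ is pseudoeffective, so it is nonnegative on that ray. Hence there is $t_j\in(0,1]$ such that $K_{Z'_j}+B_j(t_j)$ is numerically trivial over $T_j$. Also $B_j(1)-B_j(0)$ has a component that dominates $T_j$.

Let $F_j$ be a general fibre. The pair $(F_j,B_j(0)|_{F_j})$ is klt. Let $s_j>0$ be the largest $s\le t_j$ for which $(F_j,B_j(s)|_{F_j})$ is lc. Let $I$ be the set of all coefficients of all the divisors $B_j(s_j)$.

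We claim that $I$ is DCC. Suppose that $c_1>c_2>\cdots$ is a sequence in $I$ with limit $c$. Each $j$ contributes finitely many elements to $I$, so the corresponding indices $j$ tend to infinity. By \eqref{eq-slack} there are $b_k\in\Phi$ with $b_k\ge c_k>c$ and $b_k\to c$. This contradicts the DCC for $\Phi$, and proves the claim.

Let $I_0$ be the finite set given by Theorem \ref{thm-ACC}. If $s_j=t_j$, apply part (b) of that theorem to $(F_j,B_j(s_j)|_{F_j})$. If $s_j<t_j$, then this pair has an lc centre inside the support of $B_j(1)-B_j(0)$, and we apply part (a). In either case we find a coefficient $b_j$ of $B_j$ and a number $c_j\in I_0$ with
\[
b_j^{(r_j)}<c_j\le b_j .
\]
Pass to a subsequence on which $c_j=c$ is constant. Then $b_j\ge c$ and $b_j\to c$, so $b_j=c$ for large $j$ by the DCC. Thus $c$ is rational and $c<1$. But then $c^{(r_j)}=c$ for large $j$, which is a contradiction.
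\end{proof}

\begin{thm}\label{thm-adjoint}
Let $\Phi\subset[0,1]$ be a DCC set of rational numbers. There is an integer $m_0=m_0(n,\Phi)$ with the following property. Let $(W,B)$ be a projective klt pair of dimension $n$ with coefficients in $\Phi$, such that $K_W+B$ is pseudoeffective. Let $D$ be a big $\bQ$-Cartier $\bQ$-divisor. Assume that along each prime divisor the coefficient of $D$ lies in $\bZ+b\bZ$, where $b$ is the coefficient of $B$. Then $|\lfloor m_0(K_W+B+D)\rfloor|$ is birational.
\end{thm}

\begin{proof}
Replace $\Phi$ by $(\Phi\setminus\{1\})\cup\{1-\frac1k: k\ge1\}$, and let $r$ be given by Lemma \ref{lem-lower}. Choose an effective $\bQ$-divisor $E$ such that $D-E$ is ample. Let $\rho:Z\to W$ be a log resolution of $W$ and of the supports of $B$, $D$ and $E$. Set $Q=\rho^*(D-E)$, which is nef and big.

Let $B_Z$ be the strict transform of $B$ plus $1-\frac1k$ times the reduced exceptional divisor. Since $(W,B)$ is klt, we have $K_Z+B_Z\ge\rho^*(K_W+B)$ for large $k$. By Lemma \ref{lem-lower}, $K_Z+B_Z^{(r)}$ is pseudoeffective. So Proposition \ref{prop-round} shows that $|mN|$ is birational, where
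\[
m=m(n,r),\qquad N=r\bigl(K_Z+B_Z^{(r)}\bigr)+\lceil rQ\rceil .
\]

It remains to check that $\rho_*N\le r(K_W+B+D)$, for then $m_0=mr$ works. Fix a prime divisor on $W$, and let $b$ and $d$ be its coefficients in $B$ and $D$. Since $E\ge0$, it suffices to show that
\[
rb^{(r)}+\lceil rd\rceil\le rb+rd .
\]
If $b^{(r)}=b$, then $rb\in\bZ$, hence $rd\in\bZ$, and equality holds. Otherwise $r(b-b^{(r)})\ge1$ by \eqref{eq-slack}, and the inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Hurwitz}]
Let $q:X\to W=X/G$ be the quotient map. Write $K_X=q^*(K_W+B)$ with $B=\sum(1-\frac1{e_i})B_i$, where the $e_i$ are the ramification indices. Then $W$ is $\bQ$-factorial, $(W,B)$ is klt, and $K_W+B$ is pseudoeffective.

By Hilbert's Theorem 90, $L$ has a nonzero $G$-invariant rational section. Its divisor has the form $q^*D$ for a big $\bQ$-divisor $D$ on $W$. The coefficient of $D$ along $B_i$ lies in $\frac1{e_i}\bZ=\bZ+(1-\frac1{e_i})\bZ$, and its other coefficients are integers. So Theorem \ref{thm-adjoint} applies with $\Phi=\{1-\frac1k:k\ge1\}$. The sections of $\lfloor m_0(K_W+B+D)\rfloor$ pull back to invariant sections of $m_0(K_X+L)$. This proves the first assertion.

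These sections define a rational map of degree $|G|$ from $X$ onto its image. Hence $|G|\le\vol(m_0(K_X+L))$. The second inequality in \eqref{eq-Hurwitz} is Lemma \ref{lem-positive}(a) with $s=1$, since $\fr_1(L)\ge0$.
\end{proof}

\section{First Riemann--Roch coefficients and Matsusaka's theorem}\label{sec-RR}

We next compare dimensions of linear systems with volumes, at the cost of a twist by a free and big divisor. The upper bound uses leading terms of sections, as in the theory of Okounkov bodies \cite{LM09}. The lower bound embeds a Frobenius pushforward into a sum of line bundles, a device familiar from Hilbert--Kunz theory \cite{Mon83}.

\begin{lem}\label{lem-count}
Let $Y$ be a projective manifold of dimension $n$. Let $H$ be a globally generated big line bundle on $Y$, and let $M$ be any line bundle.
\begin{enumerate}
\item[(a)] $n!\,h^0(M)\le\vol(M+nH)$.
\end{enumerate}
If $M$ is big, then the following also hold.
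\begin{enumerate}
\item[(b)] $n!\,h^0(K_Y+M+(n+1)H)\ge\vol(M)$.
\item[(c)] $(K_Y+M+(2n+1)H)^{[n]}\ge\vol(M)$.
\item[(d)] If $|H|$ is birational, then so is $|K_Y+M+(n+2)H|$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose sections $h_0,\dots,h_n$ of $H$ that define a generically finite morphism $Y\to\bP^n$, and set $z_i=h_i/h_0$. After a linear change, the $z_i$ are local coordinates centred at a point $y$ with $h_0(y)\ne0$. The form
\[
\eta=h_0^{n+1}\,dz_1\wedge\dots\wedge dz_n
\]
is a nonzero regular section of $K_Y+(n+1)H$, since it is the pullback of a generator of $K_{\bP^n}\otimes\cO(n+1)$.

(a) For a nonzero section $s$ of a line bundle, let $\nu(s)\in\bZ_{\ge0}^n$ be the lexicographically smallest exponent in its Taylor series at $y$. The number of values that $\nu$ takes on a space of sections equals the dimension of that space.

Let $k\ge1$. For $0\ne s\in H^0(M)$ and $\beta\in\{0,\dots,k-1\}^n$, the section $s^kz^\beta h_0^{nk}$ of $k(M+nH)$ is regular and has value $k\nu(s)+\beta$. This value determines both $\nu(s)$ and $\beta$. Hence $h^0(k(M+nH))\ge k^nh^0(M)$. Now let $k\to\infty$.

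(b) Set $M'=K_Y+M+(n+1)H$. Spread out $Y$, $M$, $H$ and the $h_i$ over a finitely generated subring $R\subset\bC$. After localizing $R$ we may assume that all geometric fibres are smooth and integral, that $\eta$ and $h_0$ are nonzero on each of them, and that $h^0(M')$ is constant. For each large prime $p$ choose a geometric fibre $Y_p$ of characteristic $p$, with function field $\mathcal K$. Since $dz_1\wedge\dots\wedge dz_n\ne0$, the monomials $z^\beta$ with $\beta\in\{0,\dots,p-1\}^n$ form a basis of $\mathcal K$ over $\mathcal K^p$.

The trace of Frobenius gives a $p^{-1}$-linear map
\[
\Tr:H^0\bigl(Y_p,K_{Y_p}+p(M+(n+1)H)\bigr)\longrightarrow H^0(Y_p,M').
\]
Consider the map
\[
H^0(Y_p,pM)\longrightarrow H^0(Y_p,M')^{\oplus p^n},\qquad
s\longmapsto\Bigl(\Tr\bigl(s\,\eta\,z^\beta h_0^{(n+1)(p-1)}\bigr)\Bigr)_\beta .
\]
The arguments of $\Tr$ are regular because $|\beta|\le n(p-1)$. If $s$ is in the kernel, then at the generic point $\Tr(f s\eta h_0^{(n+1)(p-1)})=0$ for all $f\in\mathcal K$. The trace is nonzero at the generic point, so $s=0$. The map is therefore injective. By semicontinuity,
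\[
h^0(Y,pM)\le h^0(Y_p,pM)\le p^n\,h^0(Y_p,M')=p^n\,h^0(Y,M').
\]
Since $M$ is big, $h^0(Y,pM)/p^n$ tends to $\vol(M)/n!$ as $p\to\infty$. This proves (b).

(c) Let $H'$ be the free part of $|M'|$ on a resolution. By (b) and (a),
\[
\vol(M)\le n!\,h^0(H')\le (H'+nH)^n .
\]
The free part of $|M'+nH|$ is the sum of $H'+nH$ and an effective divisor. So its self-intersection is at least $(H'+nH)^n$.

(d) By (b), $M'$ has a nonzero section. Multiplying by it embeds $|H|$ in $|M'+H|$.
\end{proof}

The next proposition is the point at which $\fr_1$ enters.

\begin{prop}\label{prop-dominate}
There is a constant $C_0=C_0(n)$ with the following property. For every big line bundle $L$ on a projective manifold $X$ of dimension $n$, there are a birational morphism $\pi:Y\to X$ from a projective manifold, a free birational system $|H|$ on $Y$, and a positive integer $c\le C_0\lambda(L)$ such that $c\,\pi^*L-H$ is big.
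\end{prop}

\begin{proof}
Represent $L$ by a divisor, and let $t=\lfloor a(L)\rfloor+1$. Since $t>a(L)$, there is a Fujita approximation $\rho:Z\to X$, with nef part $A=\rho^*L-E$, such that $K_Z+tA$ is big. This bigness persists under further blowups, so we may assume that $E$ has simple normal crossing support.

Apply Proposition \ref{prop-round} with $r=2$, $B=0$ and $Q=tA$. We have
\[
2K_Z+\lceil 2tA\rceil\le 2(K_Z+t\rho^*L).
\]
Hence $|D|$ is birational, where $D=2m(K_X+tL)$ and $m=m(n,2)$.

Let $H$ be the free part of $|D|$ on a resolution $\pi:Y\to X$. Then $\pi^*D-H$ is effective, and
\[
\la L^{n-1}\ra\cdot D=2m\bigl(\fr_1(L)+t\,\fr_0(L)\bigr)\le 2m\,\lambda(L)\vol(L).
\]
By Lemma \ref{lem-positive}(b) we can take $c=\lfloor 2nm\lambda(L)\rfloor+1$. Since $\lambda(L)\ge1$, this gives $C_0=2nm+1$.
\end{proof}

\begin{rem}
The dependence on $a(L)$ here is optimal for every $L$. Indeed, suppose that $c\,\pi^*L-H$ is big with $H$ free and big. Then $\frac1cH$ is the nef part of a Fujita approximation, and $K_Y+(n+1)H$ is effective. So $a(L)\le(n+1)c$.
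\end{rem}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take $\pi$, $H$ and $c$ from Proposition \ref{prop-dominate}. We treat (i), (ii) and (iii) together. In each case we choose a divisor $D$, and an integer $e\ge0$ such that $eL+D-K_X$ is pseudoeffective.
\begin{itemize}
\item For (i) and (ii), take $D=K_X$ and $e=0$.
\item For (iii), take $D=0$ and $e=\lfloor n(\mu(L)+n+1)\rfloor+1$. Lemma \ref{lem-positive}(b), applied on $X$ to the nef class $K_X+sL$, shows that $eL-K_X-sL$ is big. So $eL-K_X$ is big.
\end{itemize}
In both cases $e$ is at most a dimensional constant times $\lambda$.

For $1\le k\le 2n+1$ set $M_k=\pi^*(D+mL-K_X)-kH$. Then
\[
M_k=(m-e-kc)\,\pi^*L+\pi^*(eL+D-K_X)+k(c\,\pi^*L-H).
\]
So for $m>e+(2n+1)c$ the line bundle $M_k$ is big, and
\begin{equation}\label{eq-volM}
\vol(M_k)\ge(m-e-kc)^n\vol(L).
\end{equation}
Moreover $K_Y+M_k+kH=\pi^*(D+mL)+K_{Y/X}$ has the same sections as $D+mL$.

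Lemma \ref{lem-count}(d) with $k=n+2$ now shows that $|D+mL|$ is birational. Parts (b) and (c) of that lemma, with $k=n+1$ and $k=2n+1$, combine with \eqref{eq-volM} to give
\begin{align*}
n!\,h^0(D+mL)&\ge(m-e-(n+1)c)^n\vol(L),\\
(D+mL)^{[n]}&\ge(m-e-(2n+1)c)^n\vol(L).
\end{align*}
In the other direction, both left-hand sides are at most $\vol(\pi^*(D+mL)+nH)$. For the first this is Lemma \ref{lem-count}(a), and for the second it is monotonicity of the volume. Since $c\,\pi^*L-H$ is big,
\[
\vol(\pi^*(D+mL)+nH)\le\vol(D+(m+nc)L)\le(m+nc+\mu(L))^n\vol(L).
\]
The last step is Lemma \ref{lem-positive}(a) when $D=K_X$, and is trivial when $D=0$. This proves (i), (ii) and (iii) for a large enough $C=C(n)\ge C_0$.

Finally, $|H|$ maps $Y$ birationally onto a variety of degree $H^n$, and
\[
1\le H^n\le\vol(c\,\pi^*L)\le(C\lambda)^n\vol(L).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-bounded}]
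By Theorem \ref{thm-main} and \eqref{eq-lambda}, each of the manifolds is birational to a variety of degree at most $C^n(v+w)^n/v^{n-1}$. A general projection makes it birational to a hypersurface of bounded degree in $\bP^{n+1}$.

In the singular case take a resolution $\pi:Y\to X$, and set $L=\lceil\pi^*P\rceil$. Since $P$ is integral, $L-\pi^*P$ is effective and exceptional. So $\fr_0(L)=P^n$, and Lemma \ref{lem-positive}(c) gives $\fr_1(L)=(\pi^*P)^{n-1}\cdot K_Y=P^{n-1}\cdot K_X$. The first case now applies to $(Y,L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-nonnef}]
By Theorem \ref{thm-adjoint} with $D=N$, the system $|\lfloor m_0(K_X+B+N)\rfloor|$ is birational. Let $H$ be its free part on a resolution $\pi:Y\to X$. Then $m_0\pi^*(K_X+B+N)-H$ is $\bQ$-linearly equivalent to an effective divisor. Hence $2m_0\pi^*N-H$ is pseudoeffective.

Choose an effective exceptional integral divisor $F$ with $K_Y\le\pi^*(K_X+B)+F$, and set
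\[
M=\lceil m\pi^*N\rceil+F-K_Y-(n+2)H .
\]
Then $M-(m-1-2(n+2)m_0)\pi^*N$ is pseudoeffective. So $M$ is big for $m\ge m_1:=2(n+2)m_0+2$. By Lemma \ref{lem-count}(d), the system $|\lceil m\pi^*N\rceil+F|$ is birational. Its pushforward to $X$ is contained in $|mN|$.
\end{proof}

\appendix

\section{Examples on the hypotheses and the order of the bounds}

\begin{exmp}[The twist by $K_X$ is needed]\label{ex-adjoint}
Let $S$ be a K3 surface with a very ample divisor $H$, and let $k\ge2$. Choose $k$ general points $p_1,\dots,p_k$. At each $p_i$ choose local coordinates $x_i,y_i$ given by hyperplanes. Let $S'\to S$ be the weighted blowup of all the $p_i$, with weight $k$ on $x_i$ and $k+1$ on $y_i$. Its exceptional curves $E_i$ satisfy
\[
E_i^2=-\frac1{k(k+1)},\qquad K_{S'}=2k\sum_iE_i .
\]
The ideal $(y_i^k)+\mathfrak m_{p_i}^{k+1}$ pulls back to $\cO(-k(k+1)E_i)$, and its twist by $(k+1)H$ is globally generated. So $H-kE_i$ is nef on $S'$. Averaging over $i$ shows that $H-\sum E_i$ is nef. Hence $P=2H-\sum E_i$ is a nef and big Weil divisor.

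On a resolution $\pi:X\to S'$ set $L=\lceil\pi^*P\rceil$. As in the proof of Corollary \ref{cor-bounded},
\[
\fr_0(L)=4H^2-\frac1{k+1},\qquad \fr_1(L)=\frac{2k}{k+1}.
\]
Thus $\lambda(L)\le2$ for every $k$. But a section of $mL$ is a section of $2mH$ that vanishes at $k$ general points. So $h^0(mL)=0$ whenever $h^0(S,2mH)\le k$. Parts (i) and (ii) of Theorem \ref{thm-main} therefore fail for $|mL|$ without an assumption such as the one in (iii).
\end{exmp}

\begin{exmp}[The invariant $a(L)$ is needed]\label{ex-ruled}
Let $e\ge2$ be even, and let $\Sigma$ be a curve of genus $g$ with $2g-2=e^2$. The ruled surface $X=\bP(\cO_\Sigma\oplus K_\Sigma)$ has a section $S$ with $S^2=-e^2$. Let $F$ be a fibre, and set $L=S+eF$. Its Zariski decomposition is
\[
L=P+\bigl(1-\tfrac1e\bigr)S,\qquad P=\tfrac1eS+eF .
\]
Since $K_X\cdot S=2e^2$ and $K_X\cdot F=-2$, we get
\[
\fr_0(L)=P^2=1,\qquad \fr_1(L)=P\cdot K_X=0 .
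\]
These numbers do not depend on $e$, while the irregularity of $X$ is unbounded. So Corollary \ref{cor-bounded} fails for uniruled manifolds, and $a(L)$ cannot be omitted from $\lambda(L)$.
\end{exmp}

\begin{exmp}[Sharpness]\label{ex-Fermat}
Let $X\subset\bP^{n+1}$ be the Fermat hypersurface of degree $d\ge n+2$, and let $L=\cO_X(1)$. Then $\fr_0=d$ and $\lambda=d-n-1$. By Riemann--Roch,
\[
n!\,h^0(K_X+mL)=d\Bigl(m+\frac{\lambda-1}2\Bigr)^n+O(m^{n-2})\qquad\text{as }m\to\infty .
\]
So the shift in the upper bound of Theorem \ref{thm-main}(ii) must grow linearly in $\lambda$.

Multiplying the last $n+1$ coordinates by $d$-th roots of unity gives a group of order $d^{n+1}$ for which $L$ is linearized. The right-hand side of \eqref{eq-Hurwitz} is $m_0^n\,d\,(d-n-1)^n$, which has the same order as $d\to\infty$.

Finally, the linearization in Theorem \ref{thm-Hurwitz} is needed. An ample line bundle $L$ on an abelian variety has $\fr_1=0$, but its isomorphism class is preserved by $(L^n/n!)^2$ translations.
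\end{exmp}

\end{document}
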